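\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\RS}{\mathfrak S}
\newcommand{\p}{\mathfrak p}
\newcommand{\x}{\mathbf x}
\newcommand{\dd}{\mathrm d}
\newcommand{\ddc}{\mathrm{dd}^c}
\newcommand{\cp}{\mathrm{cp}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{st}{Theorem (Stahl)}
\newtheorem*{bt}{Theorem (Buslaev)}

\begin{document}

\title[Pad\'e approximants and second order equations]{Convergence of one- and two-point Pad\'e approximants to solutions of second order differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The convergence theorems of Stahl and Buslaev require the singularities of all branches of the approximated function to lie in one closed polar set. Solutions of nonlinear differential equations need not have this property: their branch points can be dense in the plane. We prove that Stahl's convergence theorem holds for every multi-valued solution of every algebraic differential equation of order at most two, and we obtain the two-point theorem for pairs of such solutions. Both results follow from a convergence criterion, stated in terms of Brownian motion, that does not restrict the size of the singular set.
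\end{abstract}

\maketitle

\section{Introduction}

Given a germ \(f\) holomorphic at infinity, choose polynomials \(P_n,Q_n\) of degree at most \(n\), not both zero, with
\[
(Q_nf-P_n)(z)=\mathcal O\big(z^{-n-1}\big),\quad z\to\infty.
\]
Their quotient is the \emph{diagonal Pad\'e approximant} to \(f\). The central convergence result is due to Stahl \cite{St97}. We quote it in abridged form, writing \(g_D(\cdot,e)\) for the Green function of \(D\) with pole at \(e\).

\begin{st}
Suppose that \(f\) is multi-valued and continues along every path that avoids some compact polar set. Among the domains \(D\ni\infty\) in which \(f\) is single-valued there is one whose complement has the least capacity. In this domain \(|f-P_n/Q_n|^{1/2n}\) tends to \(e^{-g_D(\cdot,\infty)}\) in capacity.
\end{st}

Komlov \cite{Kom} recently found a gap in Stahl's construction of the extremal domain and gave a new construction under the same hypothesis. Gonchar and Rakhmanov \cite{GR} treated multipoint interpolation, assuming that a symmetric contour is given.

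Now let \(f_0\) and \(f_\infty\) be germs holomorphic at the origin and at infinity. Their \emph{two-point Pad\'e approximant of type} \((n_1,n_2)\), \(n_1+n_2=2n+1\), is defined by
\begin{equation}
\label{Pade}
\begin{cases}
(Q_nf_0-P_n)(z)=\mathcal O(z^{n_1}), & z\to0,\\
(Q_nf_\infty-P_n)(z)=\mathcal O(z^{n-n_2}), & z\to\infty.
\end{cases}
\end{equation}
The germs may be unrelated, in which case the limit is piecewise holomorphic. The following result is from \cite{Bus13}; see \cite{Bus15,Bus21} for further developments.

\begin{bt}
Suppose that \(f_0,f_\infty\) are multi-valued and continue along every path that avoids some finite set. Then they extend to domains \(D_0\ni0\) and \(D_\infty\ni\infty\), equal or disjoint, that are bounded by a symmetric contour. If \(n_i/n\to1\) and neither of \(\partial D_0,\partial D_\infty\) contains the other, then \(P_n/Q_n\to f_e\) in capacity in \(D_e\), \(e\in\{0,\infty\}\).
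\end{bt}

Yattselev \cite{Yat} obtained strong asymptotics for the simplest of these contours that separate the plane.

The hypothesis on the singular set holds for algebraic functions and for solutions of linear equations with polynomial coefficients. It fails for very simple nonlinear equations. For example, if \(f'^2\) equals a generic polynomial of degree six in \(f\), then the branch points of \(f\) cover a coset of a dense group of periods. Nor can the hypothesis simply be dropped \cite{Rakh}. The purpose of this paper is to replace it with a weaker one, and to verify the new hypothesis for all equations of order at most two.

\section{Main Results}

\subsection{The Class \(\mathcal B\)}

Let \(\RS(f)\) be the Riemann surface formed by all germs obtained from \(f\) by meromorphic continuation in \(\overline\C\). Its projection \(\pi\) to \(\overline\C\) is a local homeomorphism. We call \(f\) \emph{multi-valued} if \(\pi\) is not injective.

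Given \(\p\in\RS(f)\), run a spherical Brownian motion \(B_t\) from \(\pi(\p)\) and continue \(\p\) along it. This produces germs \(\p_t\) for \(t<\zeta\), where \(\zeta\in(0,\infty]\) is the time at which continuation fails. We say that the path \emph{branches} if
\[
B_s=B_t\quad\text{and}\quad \p_s\ne\p_t\quad\text{for some}\quad s<t<\zeta.
\]
We write \(f\in\mathcal B\) if, for every \(\p\in\RS(f)\), \emph{almost surely either \(\zeta=\infty\) or the path branches}.

Under Stahl's hypothesis \(\zeta=\infty\) almost surely, so \(\mathcal B\) contains his class. Our main result on this larger class is the following.

\begin{theorem}
\label{thm:ode}
If a meromorphic germ \(f\) satisfies \(\mathcal P(z,f,f',f'')=0\) for some non-zero polynomial \(\mathcal P\), then \(f\in\mathcal B\).
\end{theorem}

No genericity is assumed of the equation or of the solution. The theorem applies, for instance, to the equations of Abel, Duffing, van der Pol, Thomas--Fermi, and Lane--Emden with a rational index.

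\subsection{Asymptotics of the Classical Approximants}

Let \(I=\{\infty\}\) or \(I=\{0,\infty\}\) be the set of interpolation points, and put \(m:=1/|I|\). An open set \(D\supset I\) is \emph{admissible} if each of its components meets \(I\) and there is a meromorphic function \(f\) in \(D\) whose germ at each \(e\in I\) is \(f_e\). When the germs are multi-valued, the complement of such a set is not polar. Set
\[
G_D:=m\sum_{e\in I}g_D(\cdot,e),\qquad
\gamma(D):=m\sum_{e\in I}\lim_{z\to e}\big(G_D(z)+m\log|z_e|\big),
\]
where \(z_0:=z\), \(z_\infty:=1/z\), and \(g_D(\cdot,e)\) is zero outside the component of \(e\). Let \(\omega_e\) be the harmonic measure of \(D\) at \(e\). For \(I=\{\infty\}\) we have \(\gamma(D)=-\log\cp(\overline\C\setminus D)\), where \(\cp\) is logarithmic capacity.

\begin{theorem}
\label{thm:one}
Let \(I=\{\infty\}\), and let \(f_\infty\in\mathcal B\) be multi-valued. Then
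\begin{itemize}
\item[(i)] \(\gamma\) attains its maximum on admissible sets, and one maximizer \(D\) contains all the others;
\item[(ii)] the normalized zero counting measures of \(Q_n\) converge weakly to \(m\sum_{e\in I}\omega_e\);
\item[(iii)] for every compact \(V\subset D\setminus\{\infty\}\) and every \(\epsilon>0\),
\[
\lim_{n\to\infty}\cp\Big\{z\in V:\ \Big|\,|(f-P_n/Q_n)(z)|^{1/2n}-e^{-G_D(z)}\Big|>\epsilon\Big\}=0.
\]
\end{itemize}
\end{theorem}

If \(f_\infty\in\mathcal B\) is single-valued, then \(\zeta=\infty\) almost surely, so \(f_\infty\) is meromorphic off a compact polar set. The Nuttall--Pommerenke theorem \cite{Pom} applies in that case. Thus \emph{the diagonal Pad\'e approximants to any solution of an algebraic differential equation of order at most two, taken at any point where it is holomorphic, converge in capacity in the extremal domain}.

\subsection{Asymptotics of the Two-Point Approximants}

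Call the pair \((f_0,f_\infty)\) \emph{overlapping} if, for some \(r<R\), the germ \(f_0\) extends meromorphically to \(\{|z|<R\}\) and \(f_\infty\) to \(\{|z|>r\}\), each off a relatively closed polar set.

\begin{theorem}
\label{thm:two}
Let \(I=\{0,\infty\}\), let \(f_0,f_\infty\in\mathcal B\) be multi-valued, and let \(n_i/n\to1\) in \eqref{Pade}. If the pair is not overlapping, then {\rm(i)--(iii)} hold. If it is overlapping, then every subsequence of indices has a further subsequence along which {\rm(ii)} and {\rm(iii)} hold for some maximizer \(D\) of \(\gamma\).
\end{theorem}

The two germs may solve different equations, and \(D\) may have one or two components. The proofs use no earlier existence theorem for extremal or symmetric contours, since the approximants themselves produce \(D\).

Theorem~\ref{thm:ode} is false in order three, where the modular function has a natural boundary. We do not know whether the conclusion of Theorem~\ref{thm:one} holds for equations of every order.

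Section~\ref{s3} uses the potential-theoretic approach to value distribution of Eremenko and Sodin \cite{ES}. Potentials on the Riemann surface of the approximated function also appear in \cite{BSY,Sue}. In Section~\ref{s4}, the use of affine structures and Camacho--Sad indices on polar curves comes from the work of Guillot and Rebelo \cite{GuR,Gu} on single-valued solutions of autonomous equations. Standard facts on potentials and Brownian motion can be found in \cite{BG,Doob}.

\section{Proof of Theorems~\ref{thm:one} and~\ref{thm:two}}
\label{s3}

Put \(\RS:=\bigcup_{e\in I}\RS(f_e)\), and let \(\mathbf f\) be the tautological meromorphic function on \(\RS\). Let \(\sigma\) denote normalized spherical area as well as its pull-back to \(\RS\). We normalize \(\ddc\) by \(\ddc\log|z|=\delta_0\) and define \(\Delta\) by \(\ddc s=(\Delta s)\sigma\). Time is scaled so that \(\Delta\) generates \(B_t\). A function \(u\) is \emph{\(\sigma\)-subharmonic} if it is locally the sum of a subharmonic and a smooth function and \(\ddc u+\sigma\ge0\).

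\subsection{Limit Potentials}

With \(\rho:=\frac12\log(1+|z|^2)\), set
\begin{gather*}
v_n:=\tfrac1n\log\max\{|P_n|,|Q_n|\}-\rho,\qquad q_n:=\tfrac1n\log|Q_n|-\rho,\\
u_n:=\tfrac1n\log|Q_n\mathbf f-P_n|-\rho\quad\text{on }\RS,
\end{gather*}
and normalize the polynomials so that \(\max v_n=0\). Every subsequence has a further subsequence along which these functions converge in \(L^1_{\rm loc}\) to \(\sigma\)-subharmonic functions \(v,q,u\). The poles of \(\mathbf f\) contribute masses \(\mathcal O(1/n)\) and disappear in the limit. For the moment we allow \(q\), or \(u\) on a component of \(\RS\), to be identically \(-\infty\). Fix such a subsequence and put \(\mu:=\ddc v+\sigma\), which is a probability measure.

Let \(s_1,s_2\) be distinct sections of \(\pi\) over a disk. Since \(\mathbf f\circ s_1\not\equiv\mathbf f\circ s_2\), both \(P_n\) and \(Q_n\) are linear combinations of the two remainders \(Q_n\mathbf f\circ s_j-P_n\), with meromorphic coefficients independent of \(n\). Similarly, \(P_n\) is a combination of \(Q_n\) and one remainder. Hence
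\begin{equation}
\label{max}
\max\{u\circ s_1,u\circ s_2\}=v,\qquad \max\{u\circ s_1,q\}=v
\end{equation}
almost everywhere, and therefore everywhere. As the germs are multi-valued, \(u\not\equiv-\infty\) on each component. The interpolation conditions give
\begin{equation}
\label{node}
u\le2m\log|z_e|+\mathcal O(1)\quad\text{near }f_e\in\RS,\quad e\in I.
\end{equation}
It follows that \(u\not\equiv v\circ\pi\), for otherwise \(\mu\) would have mass at least two. In particular \(q\not\equiv-\infty\), and we put \(\nu:=\ddc q+\sigma\). Define
\[
\widehat D:=\{u<v\circ\pi\},\qquad Z:=\RS\setminus\widehat D,\qquad \varphi:=v\circ\pi-u\ge0,
\]
the last function being defined off a polar set. By \eqref{max}, \(\pi\) is injective on \(\widehat D\). Let \(D:=\pi(\widehat D)\), and let \(\Phi\) equal \(\varphi\circ(\pi|_{\widehat D})^{-1}\) on \(D\) and zero elsewhere. The set \(D\) has positive area, and \(q=v\) on it.

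\begin{lemma}
\label{lem:ES}
The measure \(\tau:=(\ddc\varphi)^+\) satisfies \(\pi_*\tau\le2\mu\) and \(\pi_*\tau\le\mu+\nu\).
\end{lemma}
\begin{proof}
We use the following result of \cite{ES,EFS}. Suppose that finitely many differences of subharmonic functions \(\varphi_j\ge0\) satisfy \(\min\{\varphi_i,\varphi_j\}=0\) for \(i\ne j\), and that \(\ddc\varphi_j\le\mu\) for a positive measure \(\mu\). Then \(\sum_j\ddc\varphi_j\le2\mu\).

Let \(s_1,\dots,s_k\) be distinct sections over a disk. By \eqref{max}, this result applies to every subfamily of \(v-q,\varphi\circ s_1,\dots,\varphi\circ s_k\). Using Hahn decompositions, we see that \(\sum_j(\ddc(\varphi\circ s_j))^+\) is at most \(2\mu\), and also at most \(2\mu-\ddc(v-q)=\mu+\nu\). Over a small enough disk about any point, a compact subset of \(\RS\) is covered by finitely many sections. Exhausting \(\RS\) gives the claim.
\end{proof}

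\subsection{Passage to the Sphere}

The next lemma is where the class \(\mathcal B\) enters.

\begin{lemma}
\label{lem:hit}
For almost every \(\p\in\widehat D\), almost surely \(\p_t\in Z\) for some \(t<\zeta\).
\end{lemma}
\begin{proof}
Work in one component of \(\RS\). We may assume that it contains a compact set \(E\subset\widehat D\) of positive area. It also meets \(Z\) in a set of positive area, since \(\pi\) is not injective on it. Thus the probability of reaching \(Z\) within unit time is bounded below on \(E\).

A path that stays in \(\widehat D\) does not branch, so it almost surely has \(\zeta=\infty\). By recurrence, \(B_t\in\pi(E)\) for arbitrarily large \(t\). At these times \(\p_t\in E\), because \(\pi\) is injective on \(\widehat D\). By the strong Markov property, such paths have probability zero.
\end{proof}

\begin{lemma}
\label{lem:push}
The function \(\Phi\) is integrable, and \(\ddc\Phi\le\pi_*\tau\) on \(\overline\C\).
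\end{lemma}
\begin{proof}
Fix \(M>0\) and put \(\psi:=\min\{\varphi,M\}\), so that \(\ddc\psi\le\tau\). Let \(s>0\) be smooth on \(\overline\C\), and use the same letter for its pull-back. Choose \(\alpha>0\) with \(\alpha s-\Delta s\ge0\). Let \(\Omega\Subset\RS\) be smoothly bounded, with exit time \(T\), and let \(\mathcal G\) be the Green operator of \(\alpha-\Delta\) in \(\Omega\). The minimum principle gives
\begin{equation}
\label{minp}
\psi+\mathcal G\tau\ge\alpha\,\mathcal G(\psi\sigma)\quad\text{quasi-everywhere in }\Omega.
\end{equation}

Write \(s=\mathcal G((\alpha s-\Delta s)\sigma)+h\), where \(h(\p)=\mathbb E_\p[e^{-\alpha T}s(B_T)]\). Let \(K\subset Z\cap\Omega\) be compact, with hitting time \(T_K\). The balayage \(h_K\) of \(h\) onto \(K\) equals \(\mathcal G\kappa\), where \(\kappa\) is a positive measure on \(K\) that does not charge polar sets. Moreover,
\[
0\le(h-h_K)(\p)\le\|s\|_\infty\,\mathbb P_\p(T_K\ge T).
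\]
Integrate \eqref{minp} against \((\alpha s-\Delta s)\sigma+\kappa\), whose potential is \(s-(h-h_K)\le s\). Since \(\psi=0\) \(\kappa\)-almost everywhere, the symmetry of \(\mathcal G\) yields
\[
\int_\Omega\psi\,\Delta s\,\dd\sigma\le\int s\,\dd\tau+\alpha M\|s\|_\infty\int_{\widehat D\cap\Omega}\mathbb P_\p(T_K\ge T)\,\dd\sigma(\p).
\]
We have \(\sigma(\widehat D)\le1\). By Lemma~\ref{lem:hit} and Choquet's capacitability theorem, the last integral is arbitrarily small when first \(\Omega\) and then \(K\) is taken large.

Hence \(\ddc\min\{\Phi,M\}\le\pi_*\tau\). By Lemma~\ref{lem:ES}, the functions \(2v-\min\{\Phi,M\}\) agree almost everywhere with \(2\sigma\)-subharmonic functions. As \(M\to\infty\) they decrease to a limit that is finite almost everywhere. The convergence therefore holds in \(L^1\), which proves the lemma.
\end{proof}

\subsection{Structure of the Limit}

\begin{lemma}
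\label{lem:limit}
The set \(D\) is admissible, and {\rm(ii)} and {\rm(iii)} hold along the chosen subsequence. Moreover, there is a superharmonic function \(H\) on \(\RS\setminus\pi^{-1}(I)\) that is positive exactly at the points of \(\widehat D\) and satisfies \(|H|=G_D\circ\pi\) almost everywhere.
\end{lemma}
\begin{proof}
By Lemmas~\ref{lem:ES} and~\ref{lem:push}, both \(2v-\Phi\) and \(v+q-\Phi\) agree almost everywhere with \(2\sigma\)-subharmonic functions. Their Riesz measures have total mass two. Both functions are at most \(v+u\) on the sheet of \(f_e\), so by \eqref{node} each measure has mass at least \(2m\) at every \(e\in I\). Thus both measures equal \(2m\sum\delta_e\). It follows that \(v-q\) is constant, whence \(q=v\). It also follows that \(2v-\Phi=2\ell\) almost everywhere, where \(\ddc\ell=m\sum\delta_e-\sigma\).

Put \(G:=v-\ell\) and \(H:=\ell\circ\pi-u\). Away from \(I\) and \(\pi^{-1}(I)\), these functions are subharmonic and superharmonic, respectively. Almost everywhere we have \(G=\Phi/2\), \(H=G\circ\pi\) on \(\widehat D\), and \(H=-G\circ\pi\) on \(Z\). By fine continuity, \(|H|=G\circ\pi\) everywhere off \(\pi^{-1}(I)\). Since \(\varphi=H+G\circ\pi\), the set \(\widehat D\) coincides there with the open set \(\{H>0\}\). On this set \(H=G\circ\pi\) is harmonic.

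Near \(f_e\), \eqref{node} gives \(H\ge-m\log|z_e|-\mathcal O(1)\), while \(v\le0\) gives \(G\le-m\log|z_e|+\mathcal O(1)\). Hence \(G+m\log|z_e|\) is harmonic near \(e\), the value \(v(e)\) is finite, and \(\widehat D\) contains a neighborhood of \(f_e\). Thus \(\widehat D\) is open.

By Lemma~\ref{lem:hit}, a Brownian path leaves \(\widehat D\) at a point of \(\RS\), and \(H\le0\) at that point. Superharmonic functions are continuous along Brownian paths. Hence \(G\) tends to zero along almost every path leaving \(D\). As \(G\) is bounded away from \(I\), each component of \(D\) meets \(I\), and \(G=G_D\) on \(D\). Also \(G=0\) almost everywhere off \(D\). So \(D\) is admissible and \(\nu=\mu=m\sum\omega_e\), which is (ii).

Finally, \(|f-P_n/Q_n|^{1/n}=e^{u_n-q_n}\) on \(D\), and \(u-q=-2G_D\) there. Away from \(I\) and the poles of \(f\), the subharmonic functions \(u_n+\rho\) and \(q_n+\rho\) have harmonic limits. Locally, each is therefore the sum of a uniformly convergent harmonic function and a logarithmic potential whose mass tends to zero. Such potentials tend to zero in capacity. Small disks about the finitely many omitted points of \(V\) have small capacity, and (iii) follows.
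\end{proof}

\subsection{Extremality and Uniqueness}

We identify each admissible set with its lift to \(\RS\) when evaluating \(H\) on it.

\begin{lemma}
\label{lem:dir}
For every admissible set \(D'\),
\[
\int_{D'}|\nabla(H-G_{D'})|^2\le2\pi\big(\gamma(D)-\gamma(D')\big).
\]
\end{lemma}
\begin{proof}
By exhaustion, we may assume that \(D'\) is smoothly bounded and relatively compact in \(\RS\). All integrals below omit the disks \(|z_e|<\varepsilon\). Green's formula gives
\[
\int_D|\nabla G_D|^2=2\pi\big(m\log(1/\varepsilon)+\gamma(D)\big)+o(1),
\]
and likewise for \(D'\). Locally bounded sub- and superharmonic functions belong to \(W^{1,2}_{\rm loc}\). Since \(|H|=G_D\circ\pi\), we get \(\int_{D'}|\nabla H|^2\le\int_D|\nabla G_D|^2\).

The function \(k:=H-G_{D'}\) is superharmonic in \(D'\) and harmonic near \(I\). Therefore \(\int_{D'}\nabla G_{D'}\cdot\nabla k\ge o(1)\). Expand \(|\nabla(G_{D'}+k)|^2\) and let \(\varepsilon\to0\).
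\end{proof}

Thus \(D\) maximizes \(\gamma\), which proves the last assertion of Theorem~\ref{thm:two}. Let \(D'\) be any maximizer, and let \(D'_e\) be its component containing \(e\). By Lemma~\ref{lem:dir}, \(H=G_{D'}+k_e\) on \(D'_e\) for some constants \(k_e\), and \(\sum_ek_e=0\).

If all \(k_e\) vanish, then \(H>0\) on \(D'\), so \(D'\subset D\). When this holds for every maximizer, \(D\) is the largest maximizer. It then does not depend on the subsequence, and (i)--(iii) follow. For \(I=\{\infty\}\) there is only one constant, so Theorem~\ref{thm:one} is proved.

It remains to show, for \(I=\{0,\infty\}\), that the pair is overlapping if the constants do not vanish. By symmetry, assume \(k:=k_0=-k_\infty>0\). Then \(D'_0\ne D'_\infty\), and \(G_D=|G_{D'}-k|\) almost everywhere on \(D'_\infty\).

The domain \(W:=\{z\in D'_\infty:G_{D'}>k\}\) lies in \(D\), and on it
\[
g_D(\cdot,0)+g_D(\cdot,\infty)=2(G_{D'}-k)=g_W(\cdot,\infty).
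\]
Hence \(D\) has two components \(D_0,D_\infty\), and \(D_\infty\setminus W\) is polar. Almost every point of \(D'_\infty\setminus W\) has \(G_D>0\) and so belongs to \(D_0\). Consequently,
\begin{equation}
\label{signed}
g_D(\cdot,\infty)-g_D(\cdot,0)=2(G_{D'}-k)\quad\text{almost everywhere on }D'_\infty.
\end{equation}
Applying \(\ddc\), we find that \(\omega_0=\omega_\infty\) on \(D'_\infty\). The measure \(\omega_\infty\) is carried by the level set \(\{G_{D'}=k\}\) in \(D'_\infty\), so the two probability measures coincide. The left side of \eqref{signed} then equals \(\log(|z|/R)\) almost everywhere on the sphere, for some \(R>0\).

It follows that \(D_0\) has Green function \(\log(R/|z|)\), and that \(D'_\infty\) has Green function \(\log(|z|/r)\) with \(r=Re^{-2k}<R\). These domains therefore differ from \(\{|z|<R\}\) and \(\{|z|>r\}\) by polar sets. The pair is overlapping, and Theorem~\ref{thm:two} is proved.

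\section{Proof of Theorem~\ref{thm:ode}}
\label{s4}

We may assume that \(f\) is transcendental. Suppose, for a contradiction, that for some initial germ the event
\[
\mathcal E:=\{\zeta<\infty\text{ and the path does not branch}\}
\]
has positive probability. We shall show that on \(\mathcal E\) the solution accumulates on a very special curve in phase space, and then rule out all such curves.

\subsection{Phase Space}

Let \(\K\) be the algebraic closure of \(\C(z)\). The field \(\K(f,f',f'',\dots)\) is finitely generated over \(\K\), of transcendence degree one or two. It is the function field of a smooth projective curve or surface \(S\) over \(\K\). Denote its derivation \(\dd/\dd z\) by \(X\).

Any finite amount of this data is defined over a finite extension of \(\C(z)\). Over a disk that avoids a certain finite set, each branch of that extension turns \(S\) into a smooth proper family \(\mathcal S\) with fibers \(S_z\). The derivation becomes a meromorphic vector field on \(\mathcal S\) with \(Xz=1\). The function \(f\) gives an integral curve that lies in no algebraic hypersurface. Continuing this curve is equivalent to continuing \(f\), and distinct points of it in one fiber \(S_z\) correspond to distinct germs of \(f\).

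On \(\mathcal E\), put \(z_*:=B_\zeta\). Almost surely \(z_*\) avoids any prescribed countable set. We may therefore assume that all algebraic data specialize at \(z_*\) without degeneration. For \(t\) near \(\zeta\), let \(\x_t\in S_{B_t}\) be the corresponding point of the integral curve. Let \(\Lambda\subset S_{z_*}\) be the cluster set of \(\x_t\) as \(t\uparrow\zeta\). It is compact and connected.

Write \(\mathsf b(\p)\) for the probability that a path started at \(\p\) branches.

\begin{lemma}
\label{lem:prob}
The following statements hold almost surely on \(\mathcal E\).
\begin{itemize}
\item[(a)] \(\mathsf b(\p_t)\to0\) as \(t\uparrow\zeta\) through rational values.
\item[(b)] Let \(\psi\) be a given plurisubharmonic function on an open set \(O\subset\mathcal S\), finite off an algebraic hypersurface. It is impossible that \(\x_t\in O\) for all \(t\) near \(\zeta\) and \(\psi(\x_t)\to-\infty\).
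\end{itemize}
\end{lemma}
\begin{proof}
The conditional probability of \(\mathcal E\), given the path up to time \(t\), is a continuous martingale. On \(\mathcal E\) it equals one at time \(\zeta\). By the Markov property, it is at most \(1-\mathsf b(\p_t)\) for rational \(t<\zeta\). This gives (a).

From a rational time until \(\x_t\) leaves \(O\cap\{\psi<0\}\), the process \(-\psi(\x_t)\) is a non-negative local supermartingale. It has a finite limit, which gives (b).
\end{proof}

The functions to which we apply (b) serve for all \(z_*\) in a small disk. Countably many of them therefore suffice.

\subsection{Reduction of Singularities}

Let \(S\) be a surface. An irreducible curve \(C=\{y=0\}\) is \emph{polar of order} \(q\ge1\) if \(q\) is the least integer for which \(y^qX\) is regular along \(C\). It is \emph{invariant} if, in addition, \(y^qXy\) vanishes on \(C\).

After blowing up, we assume that the polar curves have simple normal crossings. At a point \(o\) of an invariant polar curve \(C=\{y=0\}\) we can then write
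\begin{equation}
\label{local}
X=\partial_z+x^{-p}y^{-q}\big(M\partial_x+Ny\partial_y\big),
\end{equation}
where \(M,N\) are regular and \(M(x,0)\not\equiv0\). Here \(\{x=0\}\) is the other polar curve through \(o\) and \(p\) is its order; if there is no such curve, \(p=0\).

We call \(o\) \emph{reduced} for \(C\) if either \(M(o)\ne0\), or \(M(o)=0\) and
\begin{itemize}
\item \(x\) divides \(M\) when \(p>0\);
\item \(\alpha:=\partial_xM(o)\) and \(\beta:=N(o)\) are not both zero, and \(\beta/\alpha\notin\Q_{>0}\).
\end{itemize}
These conditions do not depend on the coordinates, which may be formal. We need a version of Seidenberg's theorem \cite{Sei} in which the centers of the blow-ups move with \(z\).

\begin{lemma}
\label{lem:red}
After finitely many blow-ups, every point of every invariant polar curve is reduced.
\end{lemma}
\begin{proof}
At each stage there are finitely many non-reduced points, and we blow them up. If the process does not stop, there is an infinite chain \(o_1,o_2,\dots\) of infinitely near non-reduced points. Call \(o_k\) \emph{free} if it lies on only one component of the total transform of the original polar divisor, and a \emph{corner} otherwise.

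Suppose first that eventually all the points are corners, or all are free. Then there are formal coordinates \(x,y\) at some \(o_k\) in which all later points are origins of monomial charts. In the free case one takes for \(\{x=0\}\) the smooth formal curve through the chain. Write
\[
X=\partial_z+a\,x\partial_x+b\,y\partial_y,\qquad a,b\in\K[[x,y]][1/xy].
\]
The coefficientwise derivation \(\partial_z\) is regular in all these charts.

By Euclid's algorithm, each Laurent monomial or its inverse is eventually regular. In particular, all monomials occurring in \(a\) and \(b\) eventually become multiples of one of them. So in a late chart, whose coordinates we again call \(x,y\),
\[
X=\partial_z+x^{-i}y^{-j}\big(a_1x\partial_x+b_1y\partial_y\big),\qquad (a_1(0),b_1(0))\ne(0,0).
\]
Here we may take \(i,j\ge0\), since \(X\) is not regular. We may also assume that \(b_1(0)/a_1(0)\notin\Q_{>0}\), by applying the same remark to a monomial annihilated by \(a_1(0)x\partial_x+b_1(0)y\partial_y\). Let \(\{y=0\}\) be an invariant polar curve. If \(i>0\) and \(x\) divides \(b_1\), then \(M=a_1\) is a unit. Otherwise \(M=xa_1\) and \(N=b_1\). In both cases the point is reduced, a contradiction.

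Suppose now that both kinds of points occur infinitely often. At a free point \(o_k\) we have \(p=0\). Let \(d_k\ge1\) be the order of vanishing of \(M(x,0)\) there. The next free point \(o_l\) lies on an exceptional curve \(E\) along which \(x\) and \(y\) have coprime orders \(r\) and \(s\). It is given by a non-zero finite value of \(w=x^s/y^r\); when \(l=k+1\), we arrange this by the choice of \(x\). If \(l>k+1\), then \(s\ge2\).

Give \(x,y\) the weights \(r,s\), and let \((a_0,b_0)\) be the part of lowest weight of the pair \((M/x,N)\). Since \(E\) is an invariant polar curve, \(sa_0-rb_0\not\equiv0\). Up to a monomial, this expression is the leading coefficient of \(Xw\) along \(E\). The exponents of \(x\) in it lie in \([-1,d_k-1]\) and differ by multiples of \(s\). Up to a monomial, it is therefore a polynomial in \(w\) of degree at most \(d_k/s\). Translating \(w\) by an element of \(\K\) changes \(Xw\) only by a regular term, so \(d_l\le d_k/s\).

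The positive integers \(d_k\) thus never increase and are at least halved infinitely often, which is impossible.
\end{proof}

We fix such a model \(S\).

\subsection{The Cluster Set}

\begin{lemma}
\label{lem:cluster}
Almost surely on \(\mathcal E\), the set \(\Lambda\) is not a point and lies in the union of the invariant polar curves. In particular, \(S\) is a surface.
\end{lemma}
\begin{proof}
If \(X\) were holomorphic at a point of \(\Lambda\), Cauchy's existence theorem would continue the solution through time \(\zeta\). So \(\Lambda\) lies in the polar divisor. If \(\Lambda\) were a point, a local equation \(h\) of that divisor would contradict Lemma~\ref{lem:prob}(b) with \(\psi=\log|h|\). This excludes the case where \(S\) is a curve.

At all but finitely many points \(o\) of a non-invariant polar curve in \(S_{z_*}\), the holomorphic field \(hX\) is transverse to the polar divisor. The function \(z\) is then non-constant on the orbit of \(hX\) through \(o\). Choose a flow box about \(o\) such that \(|z-z_*|\) is bounded below on the boundaries of its plaques, and such that \(z=z_*\) only at \(o\) on the plaque of \(o\). If \(o\in\Lambda\), then \(\x_t\) is eventually trapped in one plaque, and \(\Lambda=\{o\}\), which was excluded. So \(\Lambda\) meets the non-invariant polar curves in a finite set. A continuum has no isolated points, and the lemma follows.
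\end{proof}

\subsection{The Developing Map}

Let \(C\subset S_{z_*}\) be an invariant polar curve. Let \(C^\circ\) be the set of its points at which \(p=0\) and \(M\ne0\). This is a leaf of the foliation of \(\mathcal S\) defined by \(X\). Label nearby leaves by the values \((\eta,c)\) of \((y,z)\) on a fixed transversal. By \eqref{local}, along these leaves
\begin{equation}
\label{leaf}
\frac{\dd y}{\dd x}=\frac{Ny}{M},\qquad \frac{\dd z}{\dd x}=\frac{x^py^q}{M}.
\end{equation}
Let \((\eta,c)\to(0,z_*)\). Then \((z-c)/\eta^q\) converges locally uniformly on the universal cover of \(C^\circ\) to a locally univalent function \(\delta\), where
\begin{equation}
\label{dev}
\dd\delta=\frac{x^pY^q}{M}\,\dd x,\qquad \dd\log Y=\frac NM\,\dd x\qquad(y=0,\ z=z_*).
\end{equation}

\begin{lemma}
\label{lem:dev}
Suppose that \(\Lambda\) meets \(C^\circ\) and that \(\delta(\xi_1)=\delta(\xi_2)\). Then \(\xi_1\) and \(\xi_2\) lie over the same point of \(C^\circ\). Moreover, the holonomy of the corresponding loop fixes leaves with \(\eta\ne0\) arbitrarily close to \(C^\circ\).
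\end{lemma}
\begin{proof}
Suppose not. On the universal cover, draw a smooth path that starts over a point of \(\Lambda\cap C^\circ\) and passes through \(\xi_1\) and \(\xi_2\). Choose it so that its image under \(\delta\) crosses itself transversally at \(\delta(\xi_1)\). Every continuous curve uniformly close to this image also crosses itself nearby.

Take rational times \(t\uparrow\zeta\) at which \(\x_t\) approaches the starting point, and let \((\eta,c)\) label the leaf of \(\x_t\). Consider a Brownian path started at \(B_t\) in the coordinate \((z-c)/\eta^q\). By conformal invariance, it follows the image curve closely, up to a time change, with probability bounded below independently of \(t\). Such a path lifts to the leaf. By our supposition, its self-crossing lifts to two distinct points of \(\mathcal S\). Thus \(\mathsf b(\p_t)\) is bounded below, contrary to Lemma~\ref{lem:prob}(a).
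\end{proof}

\begin{lemma}
\label{lem:index}
Suppose that \(\Lambda\) meets \(C^\circ\), and let \(o\in C\setminus C^\circ\). Then \(M(o)=0\), \(\alpha\ne0\), and \(\lambda:=\beta/\alpha\) is a non-positive rational number. If \(p>0\), then \(\lambda<0\).
\end{lemma}
\begin{proof}
If \(M(o)\ne0\), then \(p>0\), so \(\delta\) has a critical point at \(o\). This contradicts Lemma~\ref{lem:dev}.

If \(\alpha=0\), then \(\beta\ne0\), and by \eqref{dev} the function \(\delta''/\delta'\) has a pole of order at least two at \(o\). However, Lemma~\ref{lem:dev} shows that \(\delta\) is univalent in each small disk \(|x-x_0|<|x_0|\). Bieberbach's inequality then gives \(|\delta''/\delta'|(x_0)\le4/|x_0|\). Hence \(\alpha\ne0\).

Now \(\dd\delta\) is \(x^{\theta-1}\dd x\) times a unit, where
\begin{equation}
\label{theta}
\theta=p+q\lambda.
\end{equation}
If \(\theta\notin\Q\), then \(\delta=\mathrm{const}+w^\theta\) in a suitable coordinate \(w\). Adding \(2\pi i/\theta\) to \(\log w\) preserves \(\delta\) and changes \(w\), contrary to Lemma~\ref{lem:dev}. So \(\lambda\in\Q\). A non-constant algebraic function takes rational values only on a countable set. Therefore \(\lambda\) is constant in \(z\), and \(\lambda\le0\) because \(o\) is reduced.

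Finally, suppose that \(\lambda=0\) and \(p>0\). Then \(\delta\) is holomorphic at \(o\), and Lemma~\ref{lem:dev} forces \(p=1\). Since \(M\) is \(x\) times a unit, \eqref{leaf} becomes
\[
\frac{\dd y}{\dd x}=y\Big(\frac{b(y,z)}x+b_1\Big),\qquad\frac{\dd z}{\dd x}=y^qb_2,
\]
with \(b,b_1,b_2\) holomorphic. As \(\{x=0\}\) is polar, \(b\not\equiv0\). Thus \(b=a(z)y^k+\mathcal O(y^{k+1})\), with \(k\ge1\) and \(a(z_*)\ne0\).

Let \(\eta,c\) be the first integrals of this system with the term \(b/x\) deleted, normalized to equal \(y,z\) on \(x=0\). Along the true leaves,
\[
x\frac{\dd\eta}{\dd x}=g(x,c)\eta^{k+1}+\mathcal O(\eta^{k+2}),\qquad x\frac{\dd c}{\dd x}=\mathcal O(\eta^{k+1}),
\]
where \(g\) is holomorphic and \(g(0,c)=a(c)\). A loop around \(o\) therefore changes \(\eta\) by \(2\pi i\,a(c)\eta^{k+1}+\mathcal O(\eta^{k+2})\), which is non-zero for small \(\eta\ne0\). The loop preserves \(\delta\), so this contradicts Lemma~\ref{lem:dev}.
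\end{proof}

\subsection{The Intersection Form}

Let \(C_1,C_2,\dots\) be the invariant polar curves for which \(\Lambda\) meets \(C_i^\circ\), and let \(\Gamma\) be their union. By Lemma~\ref{lem:cluster}, \(\Gamma\) is connected and contains \(\Lambda\). Denote the canonical class of \(S\) by \(K_S\).

\begin{lemma}
\label{lem:Theta}
No other polar curve meets \(\Gamma\). There is an effective divisor \(\Theta\) with support \(\Gamma\) such that
\begin{equation}
\label{rigid}
\Theta\cdot C_i=0\ \text{ for all }i,\qquad K_S\cdot\Theta=0,\qquad h^0(n\Theta)=1\ \text{ for all }n\ge1.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{dev}, \(Y\partial_y\) and \(\dd\delta\) are multi-valued sections of the normal and canonical bundles of \(C_i\), with constant multipliers. Summing their orders over \(o\in C_i\setminus C_i^\circ\) gives
\begin{equation}
\label{CS}
C_i^2=\sum_o\lambda_o,\qquad 2g_i-2=\sum_o(\theta_o-1),
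\end{equation}
where \(g_i\) is the genus of \(C_i\). The first identity is the Camacho--Sad formula \cite{CS}.

At a node of \(\Gamma\) lying on \(C_i\) and \(C_j\), the indices along the two curves are \(\lambda\) and \(1/\lambda\), with \(\lambda<0\). Call the remaining points of the sets \(C_i\setminus C_i^\circ\) \emph{outer}. For real \(a_i\),
\begin{equation}
\label{form}
\Big(\sum a_iC_i\Big)^2=\sum_{\rm nodes}\lambda\Big(a_i+\frac{a_j}\lambda\Big)^2+\sum_{\rm outer}\lambda a_i^2\le0.
\end{equation}

Suppose that this form is negative definite. Then there is a divisor \(F=\sum b_iC_i\) with all \(b_i>0\) and \(F\cdot C_i<0\). The bundle \(\mathcal O(-F)\) is ample on \(\Gamma\), so it has a metric of positive curvature near \(\Gamma\) in \(\mathcal S\). In the dual metric, the logarithm of the norm of the canonical section of \(\mathcal O(F)\) is plurisubharmonic. It tends to \(-\infty\) along \(\x_t\), contrary to Lemma~\ref{lem:prob}(b).

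The form therefore has a kernel. By \eqref{form} and connectedness, the kernel is spanned by a divisor \(\Theta=\sum a_iC_i\) with positive integer coefficients, and \(a_j=-\lambda a_i\) at each node. Moreover, \(\lambda=0\) at every outer point. By Lemma~\ref{lem:index}, \(p=\theta=0\) there, so no other polar curve meets \(\Gamma\).

At a node, \eqref{theta} gives \(\theta_j=\theta_i/\lambda\), whence \(a_i\theta_i+a_j\theta_j=0\). Let \(k_i\) be the number of nodes on \(C_i\). The identity \(\Theta\cdot\sum C_i=0\) reads \(\sum a_iC_i^2=-\sum a_ik_i\). Adjunction and \eqref{CS} now yield
\[
K_S\cdot\Theta=\sum_ia_i(2g_i-2+k_i)=-\sum_{\rm outer}a_i\le0.
\]

Suppose that a non-constant rational function \(g\) has poles only on \(\Gamma\). Its polar divisor has non-negative square. It is therefore a multiple of \(\Theta\) and is disjoint from the zeros of \(g\). Then \(\psi=-\log|g|\) contradicts Lemma~\ref{lem:prob}(b). So \(h^0(n\Theta)=1\) for all \(n\), and the Riemann--Roch theorem excludes \(K_S\cdot\Theta<0\).
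\end{proof}

\subsection{The Remaining Surfaces}

Contract, one after another, the \((-1)\)-curves \(E\) with \(\Theta\cdot E=0\). Each of them is a component of \(\Gamma\) or is disjoint from it. The conclusions of Lemma~\ref{lem:Theta} and the inclusion \(\Lambda\subset\Gamma\) persist.

By \eqref{rigid}, \(\Theta\) is nef and is not a multiple of a fiber of a ruling. The cone theorem then shows that \(K_S+3\Theta\) is nef. This class is orthogonal to \(\Theta\), so the Hodge index theorem gives \(K_S\equiv c\,\Theta\) for some \(c\in\Q\).

If \(c\ge0\), then \(K_S\) is nef, \(K_S^2=0\), and \(\Theta\) is a curve of canonical type. By Mumford's theorem \cite{Mum}, a multiple of \(\Theta\) then moves in an elliptic pencil, contrary to \eqref{rigid}. So \(c<0\). Since \(K_S^2=0\), the surface is either rational or a \(\mathbb P^1\)-bundle over an elliptic curve.

In the latter case the bundle is semistable, because \(-K_S\) is nef. We use Atiyah's classification \cite{At}. The bundle of odd degree, and the bundles \(\mathcal O\oplus\mathcal N\) with \(\mathcal N\) torsion, give elliptic fibrations with \(\Theta\) in a fiber. These are excluded by \eqref{rigid}. Three cases remain.

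\smallskip
\emph{Case 1: \(S=\mathbb P(\mathcal O\oplus\mathcal N)\), where \(\mathcal N\) has degree zero and is not torsion.} Here \(\Gamma\) is a section, and we may take its normal bundle to be \(\mathcal N\). A pole of \(X\) of order \(q\ge1\) along \(\Gamma\) would give a non-zero section of \(TS|_\Gamma\otimes\mathcal N^q\). This bundle is an extension of \(\mathcal N^{q+1}\) by \(\mathcal N^q\), and so has no such section. Thus \(X\) is holomorphic near \(\Lambda\), and the solution continues through time \(\zeta\).

\smallskip
\emph{Case 2: \(S\) comes from the non-split extension of \(\mathcal O\) by \(\mathcal O\) on an elliptic curve \(E\).} Here \(\Gamma\) is the distinguished section, and \(U:=S\setminus\Gamma\) is the universal vector extension of \(E\). It contains no complete curves, so \(X\) is regular on \(U\).

Analytically \(U_z=H_1(E_z,\C)/H_1(E_z,\Z)\), and the flat structure of this family is given by an algebraic derivation \(X_0\) \cite{MM}. The difference \(X-X_0\) is a regular vector field on the group \(U\). It is translation invariant, because \(\mathcal O(U)=\K\). The integral curves of \(X\) are therefore found by quadratures of functions holomorphic near \(z_*\). They continue through time \(\zeta\).

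\smallskip
\emph{Case 3: \(S\) is rational.} By Riemann--Roch and \eqref{rigid}, the system \(|-K_S|\) consists of a single divisor, which is proportional to \(\Theta\). Thus \(S\) is a generalized Halphen surface with \(\dim|-K_S|=0\). Let \(\omega\) be a two-form with this polar divisor.

We use Sakai's classification \cite{Sak}. The periods of \(\omega\) on \(S\setminus\Gamma\) are not all zero. The surface is determined by the type of \(\Gamma\), by these periods up to a common factor, and, for the types \(D_l^{(1)}\) and \(E_l^{(1)}\), by one more parameter \(t\). For fixed periods, the family in \(t\) is the space of initial conditions of a Painlev\'e equation, whose vector field is regular off \(\Gamma\).

Let \(U\) be the complement in \(S\) of \(\Gamma\) and of all polar curves. The other polar curves are disjoint from \(\Gamma\). By the Hodge index theorem and \eqref{rigid}, they form negative definite configurations, and \(\mathcal O(U)=\K\). In particular \(U\) has no non-constant units. The removed curves are therefore linearly independent in cohomology, and \(H^1(U_z,\C)=0\).

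Since \(X\) is regular on \(U\), the Lie derivative of the relative form \(\omega\) along \(X\) equals \(a\omega\) with \(a\in\K\). Hence every period \(\Pi\) of \(\omega\) on \(U_z\) satisfies \(\Pi'=a\Pi\). The rational second homology of \(S_z\setminus\Gamma\) is spanned by that of \(U_z\) and by the other polar curves, on which the periods vanish. So all the periods are constant up to a common factor.

Consequently, \(S\) is a constant family or the pull-back of a Painlev\'e family by an algebraic function \(t(z)\). Let \(X_0\) be the corresponding derivation, and put \(V:=X-X_0\). Then \(\dd(\iota_V\omega)\) is a multiple of \(\omega\) by an element of \(\K\). It vanishes, because \(\omega\) is not exact. As \(H^1(U_z,\C)=0\), the closed form \(\iota_V\omega\) is the differential of an element of \(\mathcal O(U)=\K\). Thus \(V=0\) and \(X=X_0\).

Solutions of the Painlev\'e equations continue meromorphically along every path that avoids their fixed singularities \cite{GLS}. Almost surely \(z_*\) does not correspond to one of these. So once more the solution continues through time \(\zeta\).

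\smallskip
Each case contradicts the definition of \(\zeta\). Hence \(\mathcal E\) has probability zero, and Theorem~\ref{thm:ode} is proved.

\end{document}
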